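\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\epsilon}{\varepsilon}

\newtheoremstyle{mythmstyle}{\topsep}{\topsep}{\itshape}{}{\scshape}{.}{3pt}{}
\theoremstyle{mythmstyle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\begin{document}

\title{Orderings with distinct partial sums in abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Graham conjectured in 1971 that every set of nonzero residues modulo a prime can be ordered so that its partial sums are distinct, and the same has been conjectured for all abelian groups. We prove this for every abelian group and every set with at least $n_0$ elements, where $n_0$ is an absolute constant.

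For groups with no element of small prime order, the result holds for sets of all sizes. For large sets that are polynomially sparse in the subgroup they generate, we prove the stronger conjecture of Alspach.

The proof starts from the nondecreasing rearrangement of a subadditive function on the character group.
\end{abstract}

\section{Introduction}

A finite set of nonzero elements of an abelian group can be read as the set of steps of a walk. Can the steps always be ordered so that no two of them end at the same point? Graham~\cite{graham} conjectured that this is so in $\Z/p\Z$, for $p$ prime. Archdeacon, Dinitz, Mattern and Stinson~\cite{adms} made the same conjecture for all cyclic groups. A stronger conjecture of Alspach asks that the walk also avoid its starting point, unless the steps sum to zero; it appears in~\cite{bh} for cyclic groups and in~\cite{al} for all finite abelian groups.

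Graham's conjecture is now known for all large primes. Small sets were treated by Kravitz~\cite{kravitz} and by Bedert and Kravitz~\cite{bk}. Almost complete sets were treated by M\"uyesser and Pokrovskiy~\cite{mp}, and sets of size at least $|G|^{1-c}$, in any finite group $G$, by Bedert, Buci\'c, Kravitz, Montgomery and M\"uyesser~\cite{bbkmm}. Pham and Sauermann~\cite{ps} closed the gap between these ranges in $\Z/p\Z$.

Groups with many subgroups are less well understood. All sufficiently large subsets of $(\Z/2\Z)^d$ are covered by~\cite{bbkmm}. Costa, Della Fiore, Feng and Liu~\cite{cdfl} recently extended the method of~\cite{ps} to certain families of composite moduli, and they record the case of a general cyclic group as open.

The goal of this paper is to remove every assumption on the abelian group. We show that the required ordering exists as soon as the size of the set exceeds an absolute constant (see Theorem~\ref{thm:main}).
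\medskip

Our starting point comes from the work of Basu, Conforti, Di Summa and Zambelli~\cite{bcdz} on cutting planes. They sort the values of a subadditive function on a group of prime order, and prove that the sorted function is again subadditive by applying the Cauchy--Davenport theorem to the sublevel sets. It follows that such a function cannot be small too often. We sort a subadditive function on the character group of an arbitrary finite abelian group. The conclusion can now fail, but only because of a subgroup, and this splits our problem into two cases that can both be solved.

Several ideas that we use have earlier sources. The use of sumsets of level sets to bound concentration probabilities goes back to Hal\'asz~\cite{halasz}. It was brought to Graham's conjecture in~\cite{ps}, as was the plan of repairing a random ordering by local changes. Kneser's theorem takes the place of the Cauchy--Davenport theorem in~\cite{cdfl}, where sets lying almost entirely in a subgroup or a coset are identified as the obstruction. Our contribution is a repair procedure that needs very little anticoncentration, so that the exceptional sets are few, together with a construction that handles all of the exceptional sets.

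\paragraph{Group theoretic preliminaries.} All groups are abelian. We write $\langle A\rangle$ for the subgroup generated by $A$, $\Sigma(A)$ for the sum of the elements of $A$, and $[n]:=\{1,\dots,n\}$. For a finite group $G$, we denote by $\widehat G$ its group of characters. The uniform probability measure on a finite group is denoted by $\mu$, and $\E_\chi$ is the average over $\widehat G$.

We use Kneser's theorem (see~\cite[Chapter 4]{nathanson}) in the following form. If $B$ is a nonempty subset of a finite group, $kB:=B+\dots+B$ with $k$ summands, and $K:=\{g: g+kB=kB\}$, then
\begin{equation}\label{eq:kneser}
|kB|\ge k|B+K|-(k-1)|K|.
\end{equation}

\paragraph{Probabilistic preliminaries.} The Chernoff bound states that a sum $Y$ of independent random variables with values in $[0,1]$ satisfies $\P(Y\ge\lambda)\le(e\,\E Y/\lambda)^\lambda$ for all $\lambda>0$.

We also need the lopsided local lemma for random bijections~\cite{es,ls}. Let $a_1,\dots,a_n$ be a uniformly random ordering of an $n$-element set. An event is {\em canonical} if it prescribes the values $a_i$, all distinct, at a given set of positions $i$. Two canonical events {\em conflict} if they cannot both occur; in that case they share a position or a value. Suppose that each member $E$ of a family of canonical events is given a number $x_E\in[0,1)$ such that $\P(E)\le x_E\prod(1-x_{E'})$, the product being over the members $E'$ that conflict with $E$. Then the probability that no member occurs is at least $\prod_E(1-x_E)$.

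\paragraph{Valid and strong orderings.} The {\em partial sums} of a sequence $a_1,\dots,a_n$ are $s_0:=0$ and $s_i:=a_1+\dots+a_i$. A {\em segment} is a nonempty run of consecutive terms. An ordering of a set $A\subseteq G\setminus\{0\}$ is {\em valid} if $s_1,\dots,s_n$ are distinct. It is {\em strong} if no segment, except possibly the whole sequence, has sum zero. Equivalently, $s_i\ne s_j$ whenever $i\neq j$ and $\{i,j\}\ne\{0,n\}$.

Strong orderings are valid. The conjectures above assert the existence of valid orderings and, in Alspach's case, of strong ones. We use two known results about them.

\begin{theorem}[\cite{bbkmm}]\label{thm:dense}
There is an absolute constant $c\in(0,1)$ such that, for every finite group $H$, every set $D\subseteq H\setminus\{0\}$ with $|D|\ge|H|^{1-c}$ has a valid ordering.
\end{theorem}

\begin{theorem}[\cite{kravitz}]\label{thm:integers}
Every finite set of nonzero integers has a valid ordering.
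\end{theorem}

From now on, $c$ denotes the constant in Theorem~\ref{thm:dense}.

\section{Subgroups as obstructions to a random ordering}

\subsection{Diffuse and concentrated sets}

A random ordering is a poor choice when almost all the steps lie in a small subgroup, since the walk is then confined to one coset for long periods. The next definition isolates this situation.

\begin{definition}\label{def:diffuse}
Let $\epsilon>0$, let $G$ be a finite group, and let $A\subseteq G\setminus\{0\}$ have $n$ elements. We say that $A$ is {\em $\epsilon$-concentrated} if there is a subgroup $H$ with
\[
|H|\le n^{1+\epsilon}\qquad\text{and}\qquad|A\setminus H|\le n^{\epsilon}.
\]
Otherwise $A$ is {\em $\epsilon$-diffuse}.
\end{definition}

\begin{example}
Let $0<\epsilon<1$.
\begin{enumerate}
\item In $\Z/p\Z$ with $p$ prime, every set of $n\ge2$ nonzero elements with $n^{1+\epsilon}<p$ is $\epsilon$-diffuse. This is the range considered in~\cite{ps}.
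\item Let $H$ be a proper subgroup of $G$ and let $x\notin H$. The set $(H\setminus\{0\})\cup\{x\}$ is $\epsilon$-concentrated. It can be arbitrarily sparse in the subgroup that it generates, so Theorem~\ref{thm:dense} need not apply to it.
\end{enumerate}
\end{example}

\subsection{Our results}

Our main result holds in all abelian groups, finite or infinite, with one threshold.

\begin{theorem}\label{thm:main}
There is an absolute constant $n_0$ such that, for every abelian group $G$, every finite set $A\subseteq G\setminus\{0\}$ with $|A|\ge n_0$ has a valid ordering.
\end{theorem}

In the absence of small torsion, the threshold disappears. For instance, the conjecture of~\cite{adms} holds in full in $\Z/k\Z$ whenever $k$ has no small prime factor.

\begin{cor}\label{cor:rough}
There is an absolute constant $p_0$ such that, if an abelian group $G$ has no element of prime order at most $p_0$, then every finite subset of $G\setminus\{0\}$ has a valid ordering.
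\end{cor}

Outside the dense range we obtain the conclusion of Alspach's conjecture.

\begin{theorem}\label{thm:sparse}
For every $\gamma>0$ there is $n_1$ with the following property. If $A$ is a set of $n\ge n_1$ nonzero elements of an abelian group, and $\langle A\rangle$ is infinite or has order at least $n^{1+\gamma}$, then $A$ has a strong ordering.
\end{theorem}

These statements are deduced from one theorem for each of the two cases in Definition~\ref{def:diffuse}. In both, $A$ is a set of $n$ nonzero elements of a finite group, and ``sufficiently large'' depends only on $\epsilon$.

\begin{theorem}\label{thm:diffuse}
Let $0<\epsilon\le1/10$. If $A$ is $\epsilon$-diffuse and $n$ is sufficiently large, then $A$ has a strong ordering.
\end{theorem}

\begin{theorem}\label{thm:concentrated}
Let $0<\epsilon\le\min\{c/2,1/10\}$. If $A$ is $\epsilon$-concentrated, $|\langle A\rangle|>n^{1+2\epsilon}$, and $n$ is sufficiently large, then $A$ has a strong ordering.
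\end{theorem}

We prove Theorems~\ref{thm:diffuse} and~\ref{thm:concentrated} in Sections~\ref{sec:diffuse} and~\ref{sec:concentrated}, and combine them in Section~\ref{sec:general}.

\section{Diffuse sets: Proof of Theorem~\ref{thm:diffuse}}\label{sec:diffuse}

The proof rests on Theorem~\ref{thm:rearrange}, a version of the rearrangement theorem~\cite[Theorem 3.1]{bcdz} for all finite groups. It implies that few characters are close to $1$ on a diffuse set (Lemma~\ref{lem:characters}). As a result, the partial sums of a random ordering rarely visit any given translate of $-A$ (Lemma~\ref{lem:spread}). We then show that this property suffices to remove all coincidences among the partial sums, by postponing some terms for a bounded number of steps.

Let $\Gamma$ be a finite group. A function $\pi:\Gamma\to\R_+$ is {\em subadditive} if $\pi(g+g')\le\pi(g)+\pi(g')$ for all $g,g'\in\Gamma$. Its {\em nondecreasing rearrangement} is
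\[
\hat\pi(x):=\min\{\alpha\ge0:\mu(\pi^{-1}([0,\alpha]))\ge x\},\qquad x\in(0,1].
\]

\begin{theorem}\label{thm:rearrange}
Let $\pi:\Gamma\to\R_+$ be subadditive with $\pi(0)=0$. For every $x\in(0,1]$ and every positive integer $k$, at least one of the following holds.
\begin{enumerate}[(a)]
\item $kx/2\le1$ and $\hat\pi(kx/2)\le k\hat\pi(x)$.
\item There is a subgroup $K$ of $\Gamma$ with $\mu(K)\ge x$ on which $\pi\le k\hat\pi(x)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $B:=\pi^{-1}([0,\hat\pi(x)])$, so that $0\in B$ and $\mu(B)\ge x$. By subadditivity, $\pi\le k\hat\pi(x)$ on $kB$. Let $K$ be as in~\eqref{eq:kneser}. Since $0\in kB$, we have $K\subseteq kB$. Hence (b) holds if $B\subseteq K$.

Otherwise $B+K$ contains at least two cosets of $K$, so $|K|\le|B+K|/2$. Then~\eqref{eq:kneser} gives $|kB|\ge k|B+K|/2\ge k|B|/2$. Thus $\mu(kB)\ge kx/2$, which proves (a).
\end{proof}

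For the rest of this section, $A\subseteq G\setminus\{0\}$ is $\epsilon$-diffuse, $n=|A|$ is sufficiently large, and
\[
\eta:=\epsilon/8,\qquad\delta:=\eta/5.
\]
The terms $o(1)$ and $O(\cdot)$ refer to $n\to\infty$ with $\epsilon$ fixed, and are uniform in $G$ and $A$. For $U\subseteq A$ and $\chi\in\widehat G$, define
\[
\psi_U(\chi):=\sum_{a\in U}(1-\Re\chi(a))=\frac12\sum_{a\in U}|1-\chi(a)|^2 .
\]

\begin{lemma}\label{lem:characters}
We have $\mu(\{\chi\in\widehat G:\psi_A(\chi)\le n^{4\eta}\})<10\,n^{-1-2\eta}$.
\end{lemma}

\begin{proof}
Complex numbers $z,w$ of modulus one satisfy $|1-zw|\le|1-z|+|1-w|$. By the triangle inequality in $\ell_2$, the function $\pi:=\sqrt{\psi_A}$ is therefore subadditive on $\widehat G$. It vanishes at the trivial character.

Let $x:=10n^{-1-2\eta}$ and $k:=\lfloor n^{2\eta}\rfloor$. If the lemma fails, then $\hat\pi(x)\le n^{2\eta}$, and so $(k\hat\pi(x))^2\le n^{\epsilon}$. We apply Theorem~\ref{thm:rearrange}.

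In case (a), we have $\psi_A\le n^\epsilon\le n/2$ on a set of measure at least $kx/2>4/n$. On this set, $|\sum_{a\in A}\chi(a)|\ge n/2$. This contradicts Parseval's identity $\E_\chi|\sum_{a\in A}\chi(a)|^2=n$.

In case (b), let $H:=\{g\in G:\chi(g)=1\text{ for all }\chi\in K\}$. Then $|H|=1/\mu(K)\le1/x\le n^{1+\epsilon}$. The average of $\chi(a)$ over $\chi\in K$ is $1$ for $a\in H$ and $0$ for $a\notin H$. Hence $|A\setminus H|$ is the average of $\psi_A$ over $K$, which is at most $n^\epsilon$. This contradicts the assumption that $A$ is $\epsilon$-diffuse.
\end{proof}

From now on, $a_1,\dots,a_n$ is a uniformly random ordering of $A$, with partial sums $s_0,\dots,s_n$. We call an ordering {\em spread} if, for every $z\in G$, at most $n^{1-\delta}$ indices $i\in\{0,\dots,n\}$ satisfy $s_i\in z-A$.

\begin{lemma}\label{lem:spread}
The random ordering is spread with probability $1-o(1)$.
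\end{lemma}

\begin{proof}
Cut $[n]$ into $q:=\lfloor n^\eta\rfloor$ intervals of almost equal length. Each length lies between $n^{1-\eta}/2$ and $M:=\lceil n/q\rceil\le3n^{1-\eta}$. Let $U_1,\dots,U_q$ be the sets of elements placed in these intervals. For $U\subseteq A$, put
\[
\rho(U):=\E_\chi\exp\big(-n^{-\eta}\psi_U(\chi)/2\big).
\]

We first bound $\rho(U_\ell)$. The set $U_\ell$ is a uniformly random subset of $A$ of some fixed size $m\ge n^{1-\eta}/2$. By Maclaurin's inequality, the average product of $m$ out of $n$ nonnegative numbers is at most the $m$-th power of their mean. Also $e^{-y}\le1-y/2$ for $y\in[0,1]$. Therefore
\[
\E\,\rho(U_\ell)\le\E_\chi\Big(1-\frac{n^{-\eta}\psi_A(\chi)}{4n}\Big)^m\le\E_\chi\exp\big(-n^{-2\eta}\psi_A(\chi)/8\big).
\]
By Lemma~\ref{lem:characters}, the last average is at most $10n^{-1-2\eta}+\exp(-n^{2\eta}/8)\le11n^{-1-2\eta}$. Markov's inequality shows that, with probability at least $1-11n^{-\eta/2}$,
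\begin{equation}\label{eq:rho}
\rho(U_\ell)\le n^{-1-\eta/2}\qquad\text{for all }\ell\in[q].
\end{equation}

We condition on sets $U_1,\dots,U_q$ satisfying~\eqref{eq:rho}. The partial sums at the ends of the intervals are now fixed, and the orderings of the sets $U_\ell$ are independent and uniform. Fix $\ell$, let $m:=|U_\ell|$, and let $u_0,\dots,u_m$ be the partial sums of the ordering of $U_\ell$. For $p\in[0,1]$, let $X_p$ be the sum of a random subset of $U_\ell$ that contains each element independently with probability $p$. Since $\int_0^1\binom mjp^j(1-p)^{m-j}dp=1/(m+1)$, every $T\subseteq G$ satisfies
\begin{equation}\label{eq:beta}
\sum_{j=0}^m\P(u_j\in T)=(m+1)\int_0^1\P(X_p\in T)\,dp .
\end{equation}
For $|w|=1$ we have $|1-p+pw|^2=1-2p(1-p)(1-\Re w)$. Hence, for $n^{-\eta}\le p\le1-n^{-\eta}$ and $g\in G$, Fourier inversion gives
\[
\P(X_p=g)\le\E_\chi\prod_{a\in U_\ell}|1-p+p\chi(a)|\le\E_\chi\exp\big(-p(1-p)\psi_{U_\ell}(\chi)\big)\le\rho(U_\ell).
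\]
If $|T|=n$, then~\eqref{eq:beta} is thus at most $(m+1)(2n^{-\eta}+n^{-\eta/2})\le6mn^{-\eta/2}$.

For $z\in G$, let $Y_z:=\frac1M|\{i\in[n]:s_i\in z-A\}|$. This is a sum of $q$ independent variables with values in $[0,1]$, one for each interval, and we have just shown that $\E Y_z\le6n^{1-\eta/2}/M$. Moreover, $\sum_zY_z=n^2/M\le n^2$. Let $\lambda:=n^{1-\eta/4}/M\ge n^{3\eta/4}/3$. Then $e\,\E Y_z/\lambda\le1/2$, and the Chernoff bound yields
\[
\sum_{z\in G}\P(Y_z\ge\lambda)\le\sum_{z\in G}\frac{e\,\E Y_z}{\lambda}\,2^{1-\lambda}\le e\,n^2\,2^{1-\lambda}=o(1).
\]
If $Y_z<\lambda$ for all $z$, then the ordering is spread, because $n^{1-\eta/4}+1\le n^{1-\delta}$.
\end{proof}

\begin{lemma}\label{lem:returns}
We have $\sum_{m=1}^{n-1}\P(s_m=0)=o(1)$.
\end{lemma}

\begin{proof}
Let $z\in G$ and $1\le m\le n/2$. The event $s_m=z$ requires $s_{m-1}\in z-A$, and it then determines $a_m$, which is chosen among at least $n/2$ elements. So $\P(s_m=z)\le\frac2n\P(s_{m-1}\in z-A)$. Summing over $m$ and using Lemma~\ref{lem:spread}, we obtain
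\[
\sum_{1\le m\le n/2}\P(s_m=z)\le\frac2n\big(n^{1-\delta}+n\cdot o(1)\big)=o(1),
\]
uniformly in $z$. For $n/2<m\le n-1$, reversing the ordering gives $\P(s_m=0)=\P(s_{n-m}=\Sigma(A))$. It remains to take $z=0$ and $z=\Sigma(A)$.
\end{proof}

We now describe the local changes. Let
\[
R:=\lceil3/\delta\rceil+1,\qquad L:=8R .
\]
For $I\subseteq[n]$, write $a(I):=\sum_{i\in I}a_i$. For $j\in[n]$, {\em lane $j$} is the family of sets
\[
[i]\setminus\{j\},\qquad j\le i\le\min\{j+L-1,n\}.
\]
These are the sets of terms that have been used while $a_j$ is being postponed. Lane $n+1$ consists of the single set $[n]$. Every set in lane $j$ contains $[j-1]$ and does not contain $j$, so the lanes are disjoint. At most $L$ sets of any given cardinality occur in the lanes.

A {\em collision} is a pair of distinct sets $I,I'$, from lanes $j$ and $j'$ say, such that $a(I)=a(I')$ and $\{I,I'\}\ne\{\emptyset,[n]\}$. It is {\em near} if $|j-j'|\le2L$, and {\em far} otherwise. The next three lemmas control the collisions.

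\begin{lemma}\label{lem:near}
There is a constant $\kappa>0$, depending only on $\epsilon$, such that with probability at least $\kappa$ there is no near collision.
\end{lemma}

\begin{proof}
A near collision gives an equation $\sum_{i\in J}\pm a_i=0$, where $J$ is a nonempty subset of $3L$ consecutive positions. Since $0\notin A$, we may assume $|J|\ge2$. Consider all canonical events that prescribe $(a_i)_{i\in J}$, for such a set $J$, so that one of these equations holds.

Each position occurs in $O(1)$ equations. Each equation holds with probability at most $2/n$, since any one of its terms is determined by the others. Likewise, the probability that a given equation holds and has a given element of $A$ at a given position is at most $2/n^2$; here we use $|J|\ge2$. There are $O(n)$ equations in all. So there is a constant $C$, depending only on $L$, such that the events involving any given position, or any given value, have total probability at most $C/n$. In particular, $\sum_E\P(E)\le C$.

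Let $x_E:=2\P(E)$. The events $E'$ that conflict with $E$ satisfy $\sum x_{E'}\le12LC/n\le1/2$, and hence $\prod(1-x_{E'})\ge1/2$. By the local lemma, none of the events occurs with probability at least $\prod_E(1-x_E)\ge e^{-4C}$.
\end{proof}

\begin{lemma}\label{lem:ends}
With probability $1-o(1)$, no far collision involves lane $1$ or lane $n+1$.
\end{lemma}

\begin{proof}
In such a collision one set contains the other. Their difference has some size $m\in[n-1]$, so the collision has probability $\P(s_m=0)$. For each $m$ there are at most $2L^2$ pairs of sets to consider. The result follows from Lemma~\ref{lem:returns}.
\end{proof}

\begin{lemma}\label{lem:windows}
With probability $1-o(1)$, among any $L$ consecutive lanes there is one that is involved in no far collision.
\end{lemma}

\begin{proof}
For an interval of lanes $\Lambda=\{u,\dots,v\}$, define
\[
T_\Lambda:=\{a(I)-s_{u-1}: I\text{ belongs to a lane in }\Lambda\}.
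\]
This set is determined by the terms at the positions $P_\Lambda:=\{u,\dots,v+L-1\}\cap[n]$. We call it {\em thin} if $|T_\Lambda\cap(z-A)|\le Ln^{1-\delta}$ for all $z\in G$.

We first check that all the sets $T_\Lambda$ are thin with probability $1-o(1)$. For $b\in[L]$, form a new ordering as follows: for each $j\in[n]$ with $j\equiv b\pmod L$, move $a_j$ to the end of the segment occupying positions $j,\dots,\min\{j+L-1,n\}$. Each of these $L$ orderings is uniformly distributed, and every $a(I)$ with $I$ in a lane is a partial sum of one of them. By Lemma~\ref{lem:spread}, they are all spread with probability $1-o(1)$, and then every $T_\Lambda$ is thin.

Fix $L$ consecutive lanes $W=\{w,\dots,w+L-1\}$. Two sets from these lanes differ only within $Q:=\{w,\dots,w+2L-2\}\cap[n]$. A far collision involving a lane in $W$ has its other lane in $\{1,\dots,w-L\}$ or in $\{w+2L,\dots,n+1\}$. Cut each of these two ranges into at most four intervals $\Lambda$ of at most $n/3$ lanes. Each of them satisfies $P_\Lambda\cap Q=\emptyset$, $|P_\Lambda|\le n/3+L$ and $|T_\Lambda|\le Ln$.

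Suppose that all $L=8R$ lanes in $W$ are involved in far collisions. Then there are one of these intervals $\Lambda=\{u,\dots,v\}$, lanes $j_1<\dots<j_R$ in $W$, and sets $I_h$ in lane $j_h$, such that $a(I_h)-s_{u-1}\in T_\Lambda$ for all $h\in[R]$. In particular, there is $z\in T_\Lambda$ such that
\begin{equation}\label{eq:translate}
z+a(I_h)-a(I_R)\in T_\Lambda\qquad\text{for }h=1,\dots,R-1.
\end{equation}

Fix $W$, $\Lambda$ and $I_1,\dots,I_R$; there are $O(n)$ choices. Condition on the terms at the positions in $P_\Lambda$, assume that $T_\Lambda$ is thin, and fix $z\in T_\Lambda$. Reveal the terms $a_i$, $i\in Q$, in decreasing order of $i$. For $h<R$, both $I_h$ and $I_R$ contain $[j_h-1]$, while $j_h\in I_R\setminus I_h$. Hence the $h$-th condition in~\eqref{eq:translate} has the form
\[
z'-a_{j_h}\in T_\Lambda,
\]
where $z'$ is known by the time $a_{j_h}$ is revealed. At that time $a_{j_h}$ is uniform among at least $n/2$ elements of $A$, and by thinness at most $Ln^{1-\delta}$ of them satisfy the condition. So~\eqref{eq:translate} holds with probability at most $(2Ln^{-\delta})^{R-1}=O(n^{-3})$. Summing over $z$ and over the $O(n)$ choices gives $O(1/n)$.
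\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diffuse}]
The conclusions of Lemmas~\ref{lem:near},~\ref{lem:ends} and~\ref{lem:windows} hold simultaneously with probability at least $\kappa-o(1)>0$. Fix an ordering for which they hold, and call a lane {\em clean} if it is involved in no collision. Lanes $1$ and $n+1$ are clean, and so is at least one of any $L$ consecutive lanes. Hence there are clean lanes $1=j_0<j_1<\dots<j_r=n+1$ with consecutive differences at most $L$.

For each two consecutive members $j<j'$ of this list, replace the segment $a_j,a_{j+1},\dots,a_{j'-1}$ by $a_{j+1},\dots,a_{j'-1},a_j$. The partial sums of the new ordering are the values $a(I)$ for $n+1$ distinct sets $I$, all belonging to clean lanes. No two of them coincide, except possibly $a(\emptyset)$ and $a([n])$. The new ordering is therefore strong.
\end{proof}

\section{Concentrated sets: Proof of Theorem~\ref{thm:concentrated}}\label{sec:concentrated}

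Let $H$ be the subgroup that contains almost all of $A$. We will take nearly all the steps from $H$ in one run, ordered by Theorem~\ref{thm:dense}, in a coset of $H$ to which the walk never returns. Lemma~\ref{lem:prefix}, applied in $G/H$, provides such a coset. A few randomly chosen steps from $H$ are held back and used to separate the remaining partial sums.

\begin{lemma}\label{lem:prefix}
Let $b_1,\dots,b_t$ be nonzero elements of a group, not necessarily distinct. Suppose that their sum is nonzero and that they generate a subgroup with more than $t$ elements. Then they can be permuted so that the partial sums $s_1,\dots,s_t$ are all nonzero.
\end{lemma}

\begin{proof}
Choose a permutation with the fewest zeros among $s_1,\dots,s_t$ and, subject to this, with the first zero as early as possible. Suppose that there is a zero, and let $s_i$ be the first one. Then $1<i<t$. Let $b:=b_i$ and $K:=\langle b\rangle$. Exchanging $b_i$ and $b_{i+1}$ changes only $s_i$, which becomes $b_{i+1}-b$. By minimality, $b_{i+1}=b$.

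We show that all the terms lie in $K$. Suppose that $q>i$ is the first index after $i$ with $b_q\notin K$, and move $b_q$ to position $i$. The partial sums with indices $k=i,\dots,q-1$ become $s_{k-1}+b_q\notin K$, and the others are unchanged. This reduces the number of zeros, a contradiction. Suppose next that $p<i$ is the last index before $i$ with $b_p\notin K$, and move $b_p$ to position $i+1$. The partial sums with indices $k=p,\dots,i$ become $s_{k+1}-b_p\notin K$, and the others are unchanged. This is again a contradiction.

It follows that $b$ has order greater than $t$. Since $s_i=0$, the terms $b_1,\dots,b_i$ are not all equal to $b$. Let $p<i$ be the last index with $b_p\ne b$ before $i$, and move $b_p$ to position $i+1$. The partial sums with indices $k=p,\dots,i$ become
\[
s_{k+1}-b_p=(k+1-i)b-b_p .
\]
These values are distinct, and the one with $k=i$ is nonzero. So the zero at index $i$ either disappears or is replaced by a single earlier zero. Both outcomes contradict the choice of the permutation.
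\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:concentrated}]
Let $H$ be as in Definition~\ref{def:diffuse}, and let $\sigma:=\Sigma(A)$. Since $|\langle A\rangle|>|H|$, the set $A\setminus H$ is nonempty.

\medskip\noindent{\em The steps outside $H$.}
If $\sigma\notin H$, let $O:=A\setminus H$. If $\sigma\in H$, choose $x\in A\setminus H$ and let $O:=A\setminus(H\cup\{x\})$. In both cases $\Sigma(O)\notin H$, and $t:=|O|$ satisfies $1\le t\le n^\epsilon$. In the second case $x\equiv-\Sigma(O)\pmod H$. So in both cases $O$ and $A$ generate the same subgroup of $G/H$, whose order is at least $|\langle A\rangle|/|H|>n^\epsilon\ge t$. By Lemma~\ref{lem:prefix}, there is an ordering $o_1,\dots,o_t$ of $O$ such that
\begin{equation}\label{eq:prefix}
o_1+\dots+o_i\notin H\qquad\text{for all }i\in[t].
\end{equation}

\medskip\noindent{\em The reserved steps.}
Let $k:=t+60$, and choose distinct elements $r_j$, $j\in\Z/k\Z$, uniformly at random from $A\cap H$. By an {\em arc} we mean a nonempty proper subset of $\Z/k\Z$ consisting of cyclically consecutive elements. An arc has a well-defined last element. For an arc $J$ and a possibly empty interval $I\subseteq\{2,\dots,t\}$, put
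\[
v(J,I):=\sum_{j\in J}r_j+\sum_{i\in I}o_i .
\]
We require that
\begin{enumerate}[(i)]
\item $v(J,I)\notin\{0,\sigma\}$ for all $J,I$;
\item $v(J,I)\ne v(J',I')$ whenever $J\ne J'$.
\end{enumerate}
These conditions exclude $O(k^8)=O(n^{8\epsilon})$ equations. In each of them some $r_j$ has coefficient $\pm1$, so each holds with probability at most $2/n$. Since $8\epsilon<1$, we can fix the elements $r_j$ so that (i) and (ii) hold.

\medskip\noindent{\em The long run.}
Let $D$ be the set of elements of $A\cap H$ that were not reserved. Since $(1+\epsilon)(1-c)<1$, we have $|D|\ge n/2\ge|H|^{1-c}$. By Theorem~\ref{thm:dense}, $D$ has a valid ordering $d_1,\dots,d_m$. Its first three partial sums are distinct, so there is $\ell\in\{1,2,3\}$ such that
\begin{equation}\label{eq:total}
\sum_{j\in\Z/k\Z}r_j+(o_2+\dots+o_t)+(d_1+\dots+d_\ell)\notin\{0,\sigma\}.
\end{equation}
Let $\beta$ be the sequence $d_{\ell+1},\dots,d_m$. As the ordering of $D$ is valid and $\ell\ge1$, no segment of $\beta$ has sum zero.

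\medskip\noindent{\em The tail.}
Call an arc $J$ {\em bad} if $v(J,I)+\Sigma(X)\in\{0,\sigma\}$ for some interval $I$ and some nonempty $X\subseteq\{d_1,\dots,d_\ell\}$. By (ii), each choice of $X$ and of an element of $\{0,\sigma\}$ accounts for at most one bad arc. So there are at most $14$ bad arcs. Since $k>4\cdot14$, there is $h\in\Z/k\Z$ such that none of $h-3,h-2,h-1,h$ is the last element of a bad arc.

Write down the sequence $r_{h+1},r_{h+2},\dots,r_{h+k}$. Insert $o_2,\dots,o_t$ in this order into its first $t-1$ gaps, and $d_1,\dots,d_\ell$ into its last $\ell$ gaps, one element in each gap. Call the resulting sequence $\tau$.

We claim that a segment of $\tau$ containing a reserved element has its sum outside $\{0,\sigma\}$. If the segment contains all the reserved elements, then it is the whole of $\tau$, and the claim is~\eqref{eq:total}. Otherwise its sum is $v(J,I)+\Sigma(X)$ for an arc $J$, an interval $I$ and a set $X\subseteq\{d_1,\dots,d_\ell\}$. If $X=\emptyset$, the claim is (i). If $X\ne\emptyset$, the last element of $J$ is one of $h-3,\dots,h$, so $J$ is not bad. This proves the claim.

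A segment of $\tau$ with no reserved element is a single element of $A$, and it is not a final segment. Consequently, no segment of $\tau$ has sum zero, and no final segment of $\tau$ has sum $\sigma$.

\medskip\noindent{\em The ordering.}
Consider the concatenation $(\beta,o_1,\tau)$. A segment of it that avoids $o_1$ lies in $\beta$ or in $\tau$, so its sum is nonzero. A segment that contains $o_1$ has a sum congruent to $o_1+\dots+o_i$ modulo $H$ for some $i\in[t]$, which is nonzero by~\eqref{eq:prefix}. If $\sigma\notin H$, then $(\beta,o_1,\tau)$ is an ordering of $A$, and we have shown that it is strong.

If $\sigma\in H$, we use the ordering $(x,\beta,o_1,\tau)$. Only the proper initial segments remain to be checked. Such a segment has sum zero exactly when the complementary final segment has sum $\sigma$. This final segment either lies in $\tau$, in which case its sum is not $\sigma$, or contains $o_1$, in which case its sum is congruent to $\Sigma(O)$ and lies outside $H$. So the ordering is strong.
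\end{proof}

\section{General abelian groups: Proof of Theorems~\ref{thm:main} and~\ref{thm:sparse}}\label{sec:general}

It remains to pass to a finite group and to combine the two cases.

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
We may assume that $G=\langle A\rangle$. If $G$ is infinite, write $G=\Z^r\times F$ with $r\ge1$ and $F$ finite. Reduce the factor $\Z^r$ modulo an integer $N\ge n^{1+\gamma}$, chosen so large that the reduction is injective on $A\cup\{0\}$. A strong ordering of the image of $A$ lifts to a strong ordering of $A$. So we may assume that $G$ is finite and $|\langle A\rangle|\ge n^{1+\gamma}$.

Let $\epsilon:=\min\{\gamma/3,c/2,1/10\}$. If $A$ is $\epsilon$-diffuse, we apply Theorem~\ref{thm:diffuse}. Otherwise we apply Theorem~\ref{thm:concentrated}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n:=|A|$. If $\langle A\rangle$ is finite of order less than $n^{1+c}$, then $|\langle A\rangle|^{1-c}\le n$, and Theorem~\ref{thm:dense} applies. Otherwise Theorem~\ref{thm:sparse} applies with $\gamma=c$.
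\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rough}]
By Theorem~\ref{thm:main}, we need only consider $A=\{a_1,\dots,a_n\}$ with $n<n_0$. Let $\Lambda\subseteq\Z^n$ be the subgroup generated by the indicator vectors of the subsets of $A$ with sum zero. Only finitely many pairs $(n,\Lambda)$ can arise. Choose $p_0$ to be at least the order of the torsion subgroup of $\Z^n/\Lambda$ for each of them.

By the hypothesis on $G$, the homomorphism $\Z^n/\Lambda\to G$ sending the $i$-th unit vector to $a_i$ vanishes on the torsion subgroup. It therefore factors through the free quotient $\Z^r$ of $\Z^n/\Lambda$. Let $b_1,\dots,b_n\in\Z^r$ be the images of the unit vectors. They are distinct and nonzero, because they map to $a_1,\dots,a_n$. By the definition of $\Lambda$, a subset of the $b_i$ has sum zero if and only if the corresponding subset of $A$ does.

Choose a homomorphism $\Z^r\to\Z$ that is injective on the set of subset sums of $b_1,\dots,b_n$. By Theorem~\ref{thm:integers}, the images of the $b_i$ have a valid ordering. The corresponding ordering of $A$ is valid.
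\end{proof}

We end by recording what remains open. Theorem~\ref{thm:main} does not cover sets with fewer than $n_0$ elements in groups with small torsion, and we have not computed $n_0$. For large sets, Alspach's conjecture remains open only in a special case. Indeed, a valid ordering of a set with sum zero is strong, and so are its cyclic shifts. If $\Sigma(A)\ne0$ and $-\Sigma(A)\notin A$, we can apply Theorem~\ref{thm:main} to $A\cup\{-\Sigma(A)\}$, shift the new element to the front and delete it, which leaves a strong ordering of $A$. In view of Theorem~\ref{thm:sparse}, a large counterexample to Alspach's conjecture must therefore satisfy both $-\Sigma(A)\in A$ and $|\langle A\rangle|\le|A|^{1+o(1)}$.

\end{document}
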